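\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\mob}{\operatorname{Mob}(S^n)}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\KO}{\widetilde{KO}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\D}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\Si}{\Sigma}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}

\begin{document}

\title{Conformally flat metrics after adding 1-handles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent If $M$ is a closed spin 4-manifold of signature zero, then
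$M\#k(S^1\times S^3)$ carries a conformally flat metric for all large $k$. The
analogous statement holds for every closed 3-manifold. In dimension $n\ge5$ it holds
for every stably parallelizable manifold after adding one more summand, which depends
only on $n$. In all dimensions we determine which manifolds are connected summands of
closed conformally flat manifolds.
\end{abstract}

\tableofcontents

\section{Introduction}

In this paper we prove the following theorem and extend it to other dimensions.

\begin{thm}\label{four}
Let $M$ be a closed connected smooth spin 4-manifold.

(1) If $M$ has signature zero, then $M\#k(S^1\times S^3)$ admits a conformally flat
metric for all sufficiently large $k$.

(2) Whatever the signature, the same is true of
$M\#(S^1\tilde\times S^3)\#k(S^1\times S^3)$, where $S^1\tilde\times S^3$ is the
nonorientable $S^3$-bundle over the circle.
\end{thm}

Here ``conformally flat'' means locally conformally flat, and $kN$ is the connected
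sum of $k$ copies of $N$. Kapovich \cite{Kap} proved that for spin $M$ there is
{\em some} closed orientable $N$ such that $M\#N$ is conformally flat. His $N$ comes
from a finite cover of a reflection orbifold built out of $M$. He was motivated by the
theorem of Taubes \cite{Taubes} that, for closed oriented $M$ and large $k$, the
manifold $M\#k\overline{\mathbb{CP}}{}^2$ has an anti-self-dual metric. Theorem
\ref{four} has the form of Taubes' theorem: one adds copies of a single standard
manifold. It shows, for instance, that $(S^2\times S^2)\#k(S^1\times S^3)$ is
conformally flat for large $k$, although $S^2\times S^2$ is not \cite{Kuiper}. The
signature condition in (1) is necessary, and for simply connected $M$ so is the spin
condition.

The general statement involves a homotopy condition. A representation $\rho$ of
$\pi_1(V)$ in the Moebius group of $S^n$ determines a vector bundle $E_\rho$ of rank
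$n+1$ over $V$, by reduction to the maximal compact subgroup $O(n+1)$. Call an
$n$-manifold $V$ {\em formally flat} if $TV\oplus\R\cong E_\rho$ for some $\rho$.
Conformally flat manifolds are formally flat. So are stably parallelizable manifolds,
in particular all exotic spheres, and so are all closed 3-manifolds.

\begin{thm}\label{main}
For every $n\ge3$ there is a closed orientable conformally flat $n$-manifold $Z_n$,
with $Z_3=S^3$ and $Z_4=S^4$, which has the following property. If $M$ is a closed
connected formally flat $n$-manifold, then
$$M\#Z_n\#k(S^1\times S^{n-1})$$
is conformally flat for all sufficiently large $k$. For $n=3,4$ the converse holds: if
this manifold is conformally flat for some $k$, then $M$ is formally flat.
\end{thm}

For $n\ge5$ our $Z_n$ is a connected sum of products $Y\times S^1$ with $Y$ negatively
curved. If an arbitrary summand is allowed, there is a complete answer in every
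dimension.

\begin{thm}\label{summand}
For a closed connected $n$-manifold $M$, $n\ge3$, and a point $p\in M$, the following
are equivalent.

(1) $M\#N$ is conformally flat for some closed manifold $N$.

(2) $M\setminus\{p\}$ is conformally flat.

(3) $M\setminus\{p\}$ is formally flat.

\noindent When these hold and $M$ is orientable, $N$ can be chosen orientable.
\end{thm}

Conjecture 1.3 in the preprint version of \cite{Kap} predicts (1), with orientable
$N$, whenever all Stiefel--Whitney classes of $M$ vanish. In dimension 4 this
hypothesis says that $M\setminus\{p\}$ is parallelizable. With the hypothesis in that
form, Theorem \ref{summand} proves the conjecture in all dimensions. In its literal
form the conjecture fails for each $n\ge5$: the Stiefel--Whitney classes of
$K3\times S^{n-4}$ vanish, but its first rational Pontryagin class rules out (3).

In dimension 3, Goldman \cite{Goldman} found closed manifolds with no conformally flat
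metric, Luo \cite{Luo} constructed such metrics with cone singularities on all closed
orientable manifolds, and Hwang proved the analogue of Kapovich's theorem, with $N$ a
connected sum of Haken manifolds (see \cite{Kap}). Further examples in dimension 4 are
in \cite{AK}, and obstructions in higher dimensions are discussed in \cite{Ruffoni}.

The proof has three steps. We first put a flat conformal structure on $M$ minus some
discs, the {\em holes}, so that along the boundary of each hole it is one of finitely
many models depending only on $n$. This step adapts the wrinkles of Eliashberg and
Mishachev \cite{EM1}; a finite list of universal holes plays a similar role in contact
topology \cite{BEM}. Next we fill each model by a punctured $Y\times S^1$, where $Y$
is a nearly geodesic hypersurface in an arithmetic hyperbolic manifold. Kapovich had
suggested that arithmetic groups might replace his reflection groups. Finally, for
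$n\le4$, we remove the summands $Y\times S^1$. A $d$-fold cover of a filling can fill
$d$ holes, whereas simplifying its topology by surgery creates a number of new holes
that does not depend on $d$. For large $d$ the simplified cover can therefore fill its
own holes as well as those of $M$.

The last step uses the fact that $Y$ is a surface or a virtually fibered 3-manifold,
and we leave the following open.

\begin{ques}
Can one take $Z_n=S^n$ for $n\ge5$?
\end{ques}

\section{Definitions and notation}

All manifolds are smooth, and $n\ge3$. We write $S^n=\R^n\cup\{\infty\}=\D\HH^{n+1}$
and $\mob=\operatorname{Isom}(\HH^{n+1})$. A {\em Moebius structure} on an
$n$-manifold is an atlas with values in $S^n$ and transition maps in $\mob$. By
Liouville's theorem it is the same thing as a conformal class of conformally flat
metrics. A local diffeomorphism $f$ to $S^n$ induces a Moebius structure, which we say
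is {\em given by $f$}. Structures on manifolds with boundary are understood to extend
slightly past the boundary.

The manifold $S^1\times S^{n-1}$ has a Moebius structure. A connected sum of Moebius
manifolds, with either choice of orientations, has a Moebius structure that agrees
with the given ones outside two small round balls \cite{Kulkarni}.

Given $\rho:\pi_1(V)\to\mob$, choose an equivariant map $\tilde V\to\HH^{n+1}$. The
pull-back of $T\HH^{n+1}$ descends to the bundle $E_\rho$ over $V$; the choice is
immaterial since $\HH^{n+1}$ is contractible. The bundle $E_\rho\oplus\R$ is the flat
bundle with fiber $\R^{n+1,1}$, so the rational Pontryagin classes of $E_\rho$ vanish.
Taking endpoints of geodesic rays identifies the unit sphere bundle of $E_\rho$ with
the flat bundle $\tilde V\times_\rho S^n$.

\begin{defn}
A {\em formal structure} on an $n$-manifold $V$ is a flat $\mob$-bundle, with holonomy
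$\rho$, together with an isomorphism $TV\oplus\R\to E_\rho$. If $V$ lies in the
boundary of an $(n+1)$-manifold $U$, so that $TV\oplus\R=TU|_V$, we say that the formal
structure {\em extends over $U$} if both the flat bundle and the isomorphism extend.
\end{defn}

Up to homotopy, the isomorphism amounts to a section of $\tilde V\times_\rho S^n$ (the
direction of the image of $\R$) and an isomorphism of $TV$ with the vertical tangent
bundle along this section. Thus the developing map of a Moebius structure, with its
differential, defines a formal structure. Since $n+1>\dim V$, a formal structure exists
as soon as $TV$ is stably isomorphic to some $E_\rho$.

We use the Gromov--Phillips theorem in the following form; see \cite{Phillips} and
\cite[\S7.2]{EM2}.

\begin{thm}\label{GP}
Let $\mathcal F$ be a foliation of codimension $n$ with normal bundle $\nu\mathcal F$.
Let $V$ be an $n$-manifold without boundary and $A\subset V$ a closed subset, either
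empty or a submanifold of codimension zero, such that no component of $V\setminus A$
is relatively compact. Then a fiberwise isomorphism $TV\to\nu\mathcal F$ which is
induced near $A$ by a map transverse to $\mathcal F$ is homotopic, relative to a
neighborhood of $A$, to one induced by a transverse map. For $A=\emptyset$, two
transverse maps inducing homotopic fiberwise isomorphisms are homotopic through
transverse maps.
\end{thm}

We apply it to the foliation of $S^n$ by points and to the horizontal foliation of
$\tilde V\times_\rho S^n$. In both cases a transverse map from an $n$-manifold induces
a Moebius structure on that manifold.

\section{Quasi-Fuchsian groups with prescribed position of the limit set}\label{groups}

Write points of $\R^n$ as $x=(y,s)\in\R^{n-1}\times\R$, and let $\HH^n$ be the open unit
ball with its Poincar\'e metric. Orthogonal projection identifies it with the
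hyperplane of $\HH^{n+1}$ bounded by the unit sphere. Let $\nu_0$ be the unit normal of
this hyperplane that points towards the ball.

Let $S\subset\HH^n$ be a connected properly embedded hypersurface with unit normal
$\nu_1$, and let $\Lambda$ be its set of accumulation points in the unit sphere. For
$p\in S$, let $G(p,\theta)\in S^n$ be the endpoint of the ray in $\HH^{n+1}$ leaving $p$
in the direction $\nu_0\cos\theta+\nu_1\sin\theta$. Thus $G(p,0)=p$. The next lemma is
standard; compare \cite{Epstein}, and see \cite{GLT} for related Moebius structures on
circle bundles.

\begin{lem}\label{gauss}
Suppose that the principal curvatures of $S$ lie in $[-\frac12,\frac12]$. Then
$S\cong\R^{n-1}$, the intrinsic geodesics of $S$ are $\sqrt2$-bilipschitz embedded in
$\HH^n$, and $G:S\times\R/2\pi\Z\to S^n\setminus\Lambda$ is a diffeomorphism.
\end{lem}

\begin{proof}
In the hyperboloid model of $\HH^{n+1}$, let $z$ be a future timelike or null vector and
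put $h=-\ip{\cdot}{z}>0$. Then $|\nabla h|\le h$, and $\Hess h$ is $h$ times the metric.
So $h''\ge h/2$ along any unit speed geodesic $\gamma$ of $S$. Taking $z=\gamma(0)$
gives $\cosh d(\gamma(0),\gamma(t))\ge\cosh(t/\sqrt2)$. It also gives a proper strictly
convex function on $S$, so $S\cong\R^{n-1}$.

Let $z$ be null. The critical points of $h|_S$ correspond to the preimages of
$[z]\in S^n$ under $G$. If $[z]\notin\Lambda$, then $h|_S$ is proper and has exactly one
critical point. It is nondegenerate, so $[z]$ is a regular value. If $[z]\in\Lambda$,
then an intrinsic geodesic ray of $S$ converges to $[z]$, and $h\to0$ along this
quasigeodesic. Hence the positive convex function $h|_S$ has no critical point.
\end{proof}

\begin{prop}\label{qf}
Let $a$ be a smooth function on $\{|y|\le1\}$. For every sufficiently small $\la>0$
there is a hypersurface $S$ as in Lemma \ref{gauss} such that:

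(1) A discrete torsion-free group $H$ of orientation-preserving isometries of $\HH^n$
preserves $S$ and $\nu_1$, and $S/H$ is compact.

(2) $\Lambda\subset\{|s-\la a(y)|<\la\}$.

(3) The axis $\{y=0\}$ meets $S$ exactly once, transversally.
\end{prop}

We obtain $S$ by a smoothed cut-and-paste of many closed totally geodesic
hypersurfaces. Han and Jiang \cite{HJ} construct nearly geodesic hypersurfaces by
cut-and-paste of two of them. The use of congruence subgroups to control the mutual
position of hyperplanes is well known; see for example \cite{BT}.

\begin{proof}
Constants implicit in $O(\cdot)$ will depend only on $a$ and $n$.

{\em Step 1: hyperplanes.} Choose functions
$\ell_i(x)=\alpha_i\cdot y+\beta_i(1+|x|^2)/2$, $1\le i\le q$, such that
$$|a(y)-\min_i\ell_i(y,0)|<\tfrac14\qquad\text{for }|y|=1.$$
This is possible. On the sphere $|y|=1$ the $\ell_i$ are arbitrary affine functions,
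and we may take $a(y_i)+\frac18+C(1-y_i\cdot y)$ with $C$ large and $\{y_i\}$ a fine net.

The point $x\in\HH^n$ corresponds to $X=(2y,2s,1+|x|^2)/(1-|x|^2)$ on the hyperboloid in
$\R^{n,1}$. For $v\in\R^{n,1}$ put $f_v(x)=\ip{X}{v}$. Then $\Hess f_v$ is $f_v$ times the
metric, and
\begin{equation}\label{grad}
\ip{\nabla f_v}{\nabla f_{v'}}=\ip{v}{v'}+f_vf_{v'}.
\end{equation}
Let $\mathcal O=\Z[\sqrt2]$ and
$\mathcal L=\mathcal O^n\times2^{1/4}\mathcal O\subset\R^{n,1}$. The quadratic form on
$\mathcal L$ is $x_1^2+\dots+x_n^2-\sqrt2x_0^2$. Its Galois conjugate is positive
definite, so $\Q\mathcal L$ contains no nonzero null vector, and the isometries of
$\HH^n$ preserving $\mathcal L$ form a cocompact lattice \cite{BHC}. Let $\Ga_m$ be the
subgroup acting trivially on $\mathcal L/m\mathcal L$. For $m\ge3$ it is torsion-free and
preserves orientation.

Choose $v_i\in\Q\mathcal L$ within Euclidean distance $\la^2$ of
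$(-\la\alpha_i,1,\la\beta_i)$. Then
\begin{equation}\label{gram}
\ip{v_i}{v_i}=1+O(\la^2),\qquad\ip{v_i-v_j}{v_i-v_j}=O(\la^2),
\end{equation}
\begin{equation}\label{fi}
f_{v_i}(x)=\frac{2}{1-|x|^2}\bigl(s-\la\ell_i(x)+O(\la^2)\bigr).
\end{equation}
Given these vectors and any $R\ge1$, the following holds for all large $m$.

\begin{itemize}
\item[$(*)$] If $v\in\Ga_mv_i$, $v'\in\Ga_mv_j$ and $|f_v(x)|,|f_{v'}(x)|\le R$ at some
point $x$, then $\ip{v}{v'}=\ip{v_i}{v_j}$. If moreover $i=j$, then $v=v'$.
\end{itemize}

Indeed, take a positive integer $N$ with all $Nv_i\in\mathcal L$. The number
$N^2(\ip{v}{v'}-\ip{v_i}{v_j})$ lies in $m\mathcal O$. It is bounded independently of $m$
by (\ref{grad}), and so is its conjugate, by the Cauchy--Schwarz inequality. A nonzero
element of $m\mathcal O$ has norm at least $m^2$ in absolute value, so this number
vanishes for large $m$. If $i=j$, it follows that $v-v'$ is null, hence zero.

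{\em Step 2: cut-and-paste.} Fix a smooth $\varphi:\R\to[0,1]$ equal to $0$ on
$(-\infty,-\frac14]$ and to $1$ on $[\frac14,\infty)$, with $\varphi'>0$ in between.
Define $\Psi:\HH^n\to\R/\Z$ by
$$\Psi(x)=\sum_{i=1}^q\ \sum_{v\in\Ga_mv_i}\bigl(\varphi(f_v(x)/\la)\bmod1\bigr).$$
By $(*)$, at most $q$ terms are nonzero near any point. So $\Psi$ is smooth and
$\Ga_m$-invariant.

Suppose $\Psi(x)=\frac12$, and consider the vectors $v$ whose terms are nonzero at $x$.
They satisfy $|f_v(x)|<\la/4$. By (\ref{grad}), (\ref{gram}) and $(*)$, their gradients
$\nabla f_v(x)$ have length $1+O(\la)$ and differ from each other by $O(\la)$. For at
least one of them $\varphi(f_v/\la)\in[\frac1{2q},1-\frac1{2q}]$, which bounds
$\varphi'(f_v/\la)$ from below. Since
$\nabla\Psi=\la^{-1}\sum\varphi'(f_v/\la)\nabla f_v$ has nonnegative coefficients, we get
$1/|\nabla\Psi|=O(\la)$, and $df_v(\xi)=O(\la)$ for each of these $v$ and each unit
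vector $\xi\perp\nabla\Psi$. Therefore
$$\Hess\Psi(\xi,\xi)=\sum_v\Bigl(\la^{-2}\varphi''(f_v/\la)\,df_v(\xi)^2
+\la^{-1}\varphi'(f_v/\la)\,f_v\Bigr)=O(1).$$
So $\Psi^{-1}(\frac12)$ is a cooriented hypersurface with principal curvatures $O(\la)$,
and it covers a closed hypersurface of $\HH^n/\Ga_m$. For small $\la$, each of its
components satisfies the hypothesis of Lemma \ref{gauss}, and (1) holds with $H$ its
stabilizer in $\Ga_m$.

{\em Step 3: position.} Consider the real-valued function
$\Psi_0=\sum_i\varphi(f_{v_i}/\la)$ and the set $S_0=\Psi_0^{-1}(\frac12)$, which do not
depend on $m$. On $S_0$ we have $|\max_if_{v_i}|<\la/4$. By (\ref{fi}), for small $\la$,
$$|s-\la\min_i\ell_i(x)|\le\la/4\qquad\text{on }S_0.$$
In particular $s=O(\la)$ on $S_0$, and the set $\Lambda_0$ of accumulation points of $S_0$
in the unit sphere lies in $\{|s-\la a(y)|\le3\la/4\}$. On the part of the axis where
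$s=O(\la)$, all $f_{v_i}$ have positive derivative and $\Psi_0$ rises from $0$ to $q$. So
the axis meets $S_0$ in a single point $x_0$, transversally.

Now fix $\la$, and let $B$ be the closed hyperbolic ball of large radius $T$ about $x_0$.
Choose $R\ge1$ bounding all $|f_{v_i}|$ on $B$, and then $m$ so that $(*)$ holds. By the
last assertion of $(*)$, $\Psi=\Psi_0\bmod1$ on $B$. Let $S$ be the component of
$\Psi^{-1}(\frac12)$ through $x_0$. It is the union of its intrinsic geodesic rays from
$x_0$. Each ray stays in $S_0$ until it first reaches $\D B$. As the ray is
$\sqrt2$-bilipschitz, the Morse lemma shows that the Euclidean diameter of its remaining
part tends to $0$ uniformly as $T\to\infty$. Hence, for large $T$, the set
$S\setminus S_0$ lies in any prescribed Euclidean neighborhood of $\Lambda_0$. This gives
(2) and (3).
\end{proof}

\section{Moebius structures with holes of finitely many types}\label{holes}

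In $\R^n$, with coordinates $(y,t)$, let $\Pi=\{|y|\le4,\ |t|\le4\}$. Let $D$ be the
closed ball of radius $3$ about the origin, and put $D^*=S^n\setminus\inte D$. Both discs
are oriented as subsets of $S^n$. Call $\{|y|\le\frac12,\ |t|\le1\}$ the {\em core} of
$\Pi$. Fix a smooth $\chi:\R\to[0,1]$ equal to $0$ for $t\le-1$ and to $1$ for $t\ge1$,
and a smooth $\zeta:\Pi\to[0,1]$ equal to $1$ near $D$ and to $0$ near $\D\Pi$.

Let $L$ be the constant, depending only on $n$, that appears in the proof of Lemma
\ref{cylinder} below. Let $\mathcal A$ be the set of pairs $(a,b)$ of smooth functions on
$\{|y|\le4\}$ with $C^1$-norms at most $L$ and with $b=0$ for $|y|\ge\frac12$. Such a pair
and a number $\la>0$ define a {\em wrinkle}
$$w:\Pi\to\R^n,\qquad w(y,t)=\bigl(y,\ \la(a(y)+t-\chi(t)b(y))\bigr).$$
It is a local diffeomorphism outside the core.

Fix $\delta>0$ with $2\delta\max|\D_t\zeta|\le\frac12$. By the Arzel\`a--Ascoli theorem
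there are pairs $(a_1,b_1),\dots,(a_r,b_r)\in\mathcal A$ which form a $\delta$-net for the
uniform norm. Then fix $\la\le1/(2L+2)$ so small that Proposition \ref{qf} applies to
$a_1,\dots,a_r$. Let $w_1,\dots,w_r$ be the resulting wrinkles. All these choices depend
only on $n$.

\begin{defn}
A {\em structure with holes} on $V$ consists of finitely many disjoint embeddings
$D\to\inte V$, the {\em holes}, and a Moebius structure on the complement of their
interiors which near each copy of $\D D$ is given by some $w_i$. The index $i$ is the
{\em type} of the hole.

A {\em socket of type $i$} is an embedding $D^*\to\inte V$, disjoint from the holes, such
that the Moebius structure near the copy of $\D D^*=\D D$ is given by $w_i$.
\end{defn}

The embeddings are understood to extend to neighborhoods of the discs. Different sockets
are always disjoint. In an oriented manifold we require holes and sockets to preserve
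orientation.

Given a hole and a socket of the same type, we can delete their interiors and identify
the two copies of $\D D$. The Moebius structures fit together, since $w_i$ gives the
structure on both sides. We call this {\em filling the hole}. On the underlying oriented
manifolds it is a connected sum if the two discs lie in different components. If they lie
in the same component, it adds a summand $S^1\times S^{n-1}$.

For $S$ and $H$ as in Proposition \ref{qf}, the quotient $Y=S/H$ is a closed orientable
$(n-1)$-manifold, negatively curved by the Gauss equation. For an integer $\mu\ge1$, let
$X(Y,\mu)$ be the manifold $Y\times\R/2\pi\Z$ with the Moebius structure whose developing
map is $(p,\theta)\mapsto G(p,\mu\theta)$.

\begin{prop}\label{socket}
For each $i$ there are $Y_i$ as above and an odd $\mu_i$ such that $X(Y_i,\mu_i)$, suitably
oriented, has a socket of type $i$.
\end{prop}

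\begin{proof}
Apply Proposition \ref{qf} to $a_i$, and put $\Omega=S^n\setminus\Lambda$. By Lemma
\ref{gauss}, $G:S\times\R\to\Omega$ is the universal covering. Let
$$j(y,t)=(y,\la(a_i(y)+t)),\qquad C=j\bigl(\{|y|\le\tfrac23,\ |t|\le L+5\}\bigr).$$
By (2), $\Lambda\subset\inte j(D)$. On $\Lambda$ we also have $|s|\le\frac12$, hence
$|y|>\frac23$. So $\Omega$ contains $C$ and the circle $\{y=0\}\cup\{\infty\}$. By (3), this
circle crosses $S=G(S\times\{0\})$ once, and therefore generates $\pi_1(\Omega)=\Z$.

By the disc theorem there is a diffeomorphism $J$ of $S^n$ equal to $j$ near $D$. Near
$D^*$ it takes values in $\Omega$, and so lifts to an embedding $\tilde J$ into
$S\times\R$. The set $\D D\cap\{|y|\le\frac23\}$ consists of an upper disc, where $t>1$,
and a lower disc, where $t<-1$. The map $\tilde J$ sends them into lifts $C_+$ and $C_-$ of
$C$. These lifts are different. Otherwise the circle above, which consists of an arc in
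$J(D^*)$ and an arc in $C$, would lift to a closed curve.

Since $|b_i|\le L$, there is a diffeomorphism $g$ of $C$, equal to the identity near $\D C$,
with $g(j(y,t))=j(y,t-b_i(y))$ for $|t|\le4$. Let $\tilde g$ be the diffeomorphism of
$S\times\R$ that lifts $g$ on $C_+$ and is the identity elsewhere. Then
$e=\tilde g\circ\tilde J$ is an embedding of $D^*$, and $G\circ e=w_i$ near $\D D$.

The finitely generated linear group $H$ is residually finite. So the projection of
$e(D^*)$ to $S$ embeds in $Y_i=S/H'$ for some subgroup $H'$ of finite index. For large odd
$\mu_i$, the disc $e(D^*)$ then embeds in
$(S\times\R)/(H'\times2\pi\mu_i\Z)\cong X(Y_i,\mu_i)$.
\end{proof}

We now show that holes of these $r$ types suffice for every formal structure. Put
$\Si=S^{n-1}$.

\begin{lem}\label{cylinder}
Let $f$ be a local diffeomorphism from a neighborhood of $\Si\times\{0\}$ in $\Si\times\R$
to $S^n$. Then $\Si\times[0,1]$, with either orientation, has a structure with holes which
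is given by $f(x,t)$ near $t=0$ and by $f(x,t-1)$ near $t=1$.
\end{lem}

\begin{proof}
Give $S^n$ a round metric, and give $\Si$ the metric induced by $f(\cdot,0)$. Let $N(x,s)$
be the normal exponential map of this immersion, with $s>0$ on the side of $\D_tf$. It is a
local diffeomorphism for small $|s|$.

Let $\eps>0$ be so small that the exponential maps of $\Si$ are 2-bilipschitz on balls of
radius $9\eps$. Let $P\subset\Si$ be a maximal $\eps/4$-separated set. A closed ball of
radius $8\eps$ contains at most $c=c(n)$ points of $P$. So we can partition $P$ into sets
$P_1,\dots,P_c$, in each of which distinct points are more than $8\eps$ apart. Fix a smooth
$\beta:[0,\infty)\to[0,1]$ equal to $1$ on $[0,\frac14]$ and to $0$ on $[\frac12,\infty)$.
The functions
$$\psi_j(x)=\sum_{p\in P_j}\beta(d(x,p)/\eps)\Big/\sum_{p\in P}\beta(d(x,p)/\eps)$$
form a partition of unity, and $\eps|\nabla\psi_j|$ is bounded in terms of $n$. Put
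$t_j=10j-5$, and define on $\Si\times[0,10c]$
$$u(x,t)=t-10c\sum_{j=1}^c\chi(t-t_j)\psi_j(x),\qquad\Phi(x,t)=N(x,\eps\la u(x,t)).$$
Then $u=t$ near $t=0$ and $u=t-10c$ near $t=10c$.

For $p\in P_j$, embed $\Pi$ by $(y,t)\mapsto(\exp_p(\eps y),t_j+t)$, using an orthonormal
frame at $p$ for which this map preserves orientation. These boxes are disjoint. Outside
their cores $\D_tu=1$, so $\Phi$ is a local diffeomorphism there if $\eps$ is small. In the
coordinates of a box, $u=a(y)+t-\chi(t)b(y)$, where
$$a(y)=t_j-10c\sum_{l<j}\psi_l(\exp_p(\eps y)),\qquad b(y)=10c\,\psi_j(\exp_p(\eps y)).$$
The $C^1$-norms of $a$ and $b$ are bounded by a constant depending only on $n$. This is our
constant $L$. Thus $(a,b)\in\mathcal A$; let $w$ be its wrinkle.

Compose $\Phi$ with the stereographic projection taking $f(p,0)$ to $0$ and with a suitable
similarity of ratio proportional to $1/\eps$. On the box it then takes the form
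$\Theta\circ w$, where $\Theta$ tends to the identity in $C^1$ on compact sets as
$\eps\to0$, uniformly in $p$. Choose $(a_i,b_i)$ within $\delta$ of $(a,b)$, and replace
$\Theta\circ w$ by
\begin{equation}\label{interp}
\zeta w_i+(1-\zeta)\,\Theta\circ w.
\end{equation}
As $\eps\to0$, the $C^1$-distance from (\ref{interp}) to $\zeta w_i+(1-\zeta)w$ tends to
zero uniformly. The latter map is uniformly bounded in $C^1$ and preserves $y$. Outside the
core its Jacobian is at least $\la(1-2\delta|\D_t\zeta|)\ge\la/2$. So for small $\eps$ the
map (\ref{interp}) is a local diffeomorphism outside the core. It is unchanged near $\D\Pi$
and equals $w_i$ near $D$.

Doing this in every box gives a structure with holes on $\Si\times[0,10c]$. At each end its
germ is that of $N(x,\eps\la t)$. This differs from $f$ by a germ of a diffeomorphism that
fixes $\Si\times\{0\}$ pointwise and preserves its two sides. By uniqueness of collars, a
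reparametrization of the cylinder gives the required structure.
\end{proof}

\begin{prop}\label{soft}
Let $V$ be a compact connected $n$-manifold with a formal structure that comes from a
Moebius structure near $\D V$. Let $B\subset\inte V$ be an oriented $n$-disc. Then this
Moebius structure extends to a structure with holes on $V$, all of whose holes lie in $B$
and preserve orientation. The boundary of $V$ may be empty.
\end{prop}

\begin{proof}
Add an open collar to $V$ and remove the center of $B$. Apply Theorem \ref{GP} relative to a
closed neighborhood of the collar, and cut off the resulting homotopy near the center of
$B$. We obtain a Moebius structure on $V\setminus\inte B$ extending the given one. Near
$\D B=\Si$ it is given by a local diffeomorphism $f_1$ whose differential extends to a
fiberwise isomorphism $TB\to TS^n$. To see this, lift the map $B\to\tilde V\times_\rho S^n$
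to $\tilde V\times S^n$ and project to $S^n$.

Since $B$ is contractible, this fiberwise isomorphism is homotopic to the differential of an
embedding $f_0:B\to S^n$. By Theorem \ref{GP} again, $f_0$ and $f_1$ are joined by a path
$f_\tau$ of local diffeomorphisms defined on a fixed neighborhood of $\Si$.

For each $\tau$, Lemma \ref{cylinder} gives a cylinder with holes that has the germ $f_\tau$
at both ends. Being a local diffeomorphism is a $C^1$-open condition. So by a cut-off near
the ends we can change these germs to $f_{\tau'}$ and $f_{\tau''}$, for any $\tau',\tau''$
close enough to $\tau$. By compactness of $[0,1]$, finitely many such cylinders stack up to
a cylinder with holes that joins $f_1$ to $f_0$. Cap its $f_0$ end with the disc $B$,
carrying the structure given by $f_0$. The result is the required structure with holes
on $B$.
\end{proof}

\section{Proofs of the main theorems}

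Call a class $\mathcal C$ of closed connected oriented $n$-manifolds {\em sufficient} if for
every $d$ some member of $\mathcal C$ has a Moebius structure, without holes, that contains
$d$ sockets of each type. Let $\mathcal H_n$ be the class of the manifolds
$k(S^1\times S^{n-1})$.

\begin{prop}\label{suff}
(1) For every $n\ge3$, the class consisting of the single manifold
$(Y_1\times S^1)\#\dots\#(Y_r\times S^1)$ is sufficient.

(2) The classes $\mathcal H_3$ and $\mathcal H_4$ are sufficient.
\end{prop}

Part (1) is immediate. The $d$-fold cover $X(Y_i,d\mu_i)$ of $X(Y_i,\mu_i)$ has $d$ sockets
of type $i$ and is again diffeomorphic to $Y_i\times S^1$, and we take the connected sum
over $i$. For part (2) we need two observations.

\begin{lem}\label{absorb}
Let $\mathcal C$ be closed under connected sum with $S^1\times S^{n-1}$. Suppose there is a
number $h$ such that, for every $d$, some member of $\mathcal C$ has a structure with at most
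$h$ holes and with $d$ sockets of each type. Then $\mathcal C$ is sufficient.
\end{lem}

\begin{proof}
Take a member with $d+h$ sockets of each type, and fill all its holes using its own sockets.
\end{proof}

\begin{lem}\label{surgery}
Let $R$ be a compact submanifold of codimension zero in a closed oriented Moebius manifold
$X$. Let $U$ be a compact oriented $(n+1)$-manifold with $\D U=R\cup R'$ and
$R\cap R'=\D R=\D R'$. If the formal structure of $R$ extends over $U$, then the Moebius
structure of $X\setminus\inte R$ extends to a structure with holes on
$X'=(X\setminus\inte R)\cup R'$.
\end{lem}

\begin{proof}
Attach $U$ to $X\times[0,1]$ along $R\times\{1\}$. The formal structure of $X$ extends over
this cobordism, and its restriction to $X'$ is the old one outside $R'$. After a homotopy it
is also the old one near $\D R'$. Apply Proposition \ref{soft} to each component of $R'$.
\end{proof}

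Once chosen, the same piece $R'$, with the same holes, can replace any homeomorphic lift of
$R$ to a finite cover of $X$. This is how we keep the number of holes bounded.

\begin{proof}[Proof of Proposition \ref{suff}(2)]
{\em Step 1: surgery on $Y\times S^1$.} Fix $i$ and write $Y=Y_i$, $\mu=\mu_i$. If $n=3$,
then $Y$ is a surface of genus at least $2$; let $\Delta\subset Y$ be a disc. If $n=4$, then
$Y$ is a closed negatively curved 3-manifold. It is hyperbolic by Perelman's geometrization
theorem \cite{MT}, so by Agol's theorem \cite{Agol} it has a finite cover that fibers over
the circle. Sockets lift to covers, so we may assume that $Y$ itself fibers, with connected
fiber $F$ of genus at least $2$. Let $\Delta=F\times[0,1]$ be a neighborhood of a fiber.

We claim that the formal structure of $X(Y,\mu)$ on $R=\Delta\times S^1$ extends over
$U=\Delta\times D^2$. The holonomy factors through $\pi_1(Y)$, so the flat bundle extends.
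Use the equivariant map $(p,\theta)\mapsto p\in\HH^{n+1}$. Then $E_\rho=TY\oplus\R^2$, where
$\R^2$ is spanned by $\nu_0,\nu_1$, and the developing section is
$(\cos\mu\theta,\sin\mu\theta)$. If $A$ denotes the shape operator of $S$, the differential of
the developing map is $1-\sin(\mu\theta)A$ on $TY$, and it sends $\D_\theta$ to
$\mu(-\sin\mu\theta,\cos\mu\theta)$. We also have $TU=T\Delta\oplus\R^2$, with outward normal
$(\cos\theta,\sin\theta)$ along $R$. Since $\|A\|\le\frac12$, the isomorphism
$TU|_R\to E_\rho$ is homotopic to the sum of the identity of $T\Delta$ and the rotation of
$\R^2$ through $(\mu-1)\theta$. As $\mu-1$ is even, this loop of rotations is contractible in
$SO(3)$. The bundle $T\Delta$ has a trivial line summand, so the claim follows.

Pull back the Moebius structure by a diffeomorphism isotopic to the identity, so that the
socket becomes disjoint from $R$. This changes the formal structure only by a homotopy. Lemma
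\ref{surgery} now gives a structure with holes on $R'=\D\Delta\times D^2$, which we fix.

For $d\ge1$ let $Y^{(d)}\to Y$ be a connected $d$-fold cover. If $n=4$, take the one induced
from the base circle. The corresponding cover $Y^{(d)}\times S^1$ contains $d$ sockets of type
$i$ and $d$ lifts of $R$. Replace {\em one} of these lifts by $R'$. We get a structure with $d$
sockets, and with a number of holes independent of $d$, on
$$\D\bigl((Y^{(d)}\setminus\inte\Delta)\times D^2\bigr).$$
For $n=3$ this is the boundary of a 4-ball with 1-handles, so it belongs to $\mathcal H_3$. For
$n=4$ we have $Y^{(d)}\setminus\inte\Delta\cong F\times[0,1]$, and the manifold is
$F\times S^2$.

Take the connected sum over $i$ and apply Lemma \ref{absorb}. For $n=3$ this finishes the proof.
For $n=4$ it gives a Moebius structure without holes, with a socket of each type, on a manifold
$$X=(F_1\times S^2)\#\dots\#(F_r\times S^2)\#k(S^1\times S^3).$$

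{\em Step 2: surgery on $F\times S^2$.} In the $i$-th summand of $X$ take $R_i=D^2\times S^2$,
where $D^2$ is a disc in $F_i$. After an isotopy, the $R_i$ miss the sockets and the discs used
to form the connected sum. Since $R_i$ is simply connected, the flat bundle over it is trivial.
Since $\pi_2(O(5))=0$, the formal structure extends over $D^2\times D^3$. Lemma \ref{surgery}
gives a structure with holes on $R_i'=\D D^2\times D^3$, which we fix.

Choose a homomorphism $\pi_1(X)\to\Z$ that is onto on each $\pi_1(F_i)$. The associated $d$-fold
cyclic cover of $X$ has $d$ sockets of each type. It is a connected sum of copies of
$S^1\times S^3$ and of the $r$ manifolds $F_i^{(d)}\times S^2$, where $F_i^{(d)}$ is a connected
cover of $F_i$. For each $i$, replace one lift of $R_i$ by $R_i'$. This turns
$F_i^{(d)}\times S^2$ into
$$\D\bigl((F_i^{(d)}\setminus\inte D^2)\times D^3\bigr)\in\mathcal H_4.$$
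The number of holes does not depend on $d$, so $\mathcal H_4$ is sufficient by Lemma
\ref{absorb}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $n\ge5$ let $Z_n$ be the manifold of Proposition \ref{suff}(1), and for $n=3,4$ let
$Z_n=S^n$. In all cases the manifolds $Z_n\#k(S^1\times S^{n-1})$ form a sufficient class. They
admit orientation-reversing diffeomorphisms, so connected sums with them are unambiguous.

Let $M$ be formally flat. By Proposition \ref{soft} it has a structure with holes, all coherently
oriented and contained in one disc. Fill them using one member of the sufficient class that has
enough sockets. (If there are no holes, take the connected sum.) This gives a Moebius structure on
$M\#Z_n\#k_0(S^1\times S^{n-1})$ for some $k_0$. Connected sums with $S^1\times S^{n-1}$ give
every $k\ge k_0$.

We turn to the converse. Every closed 3-manifold is formally flat. Indeed, stable vector bundles
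over a 3-complex are classified by their first two Stiefel--Whitney classes, and for $TM$ the
second is the square of the first. So $TM$ is stably isomorphic to the sum of $\R$ and three copies
of $\det TM$, which is a flat $O(4)$-bundle.

Let $n=4$, and suppose that $X=M\#k(S^1\times S^3)$ has a Moebius structure with holonomy $\rho$.
Let $\kappa:X\to M$ collapse the punctured summand $N_0$ of $k(S^1\times S^3)$. As $S^1\times S^3$
is parallelizable, $TX$ is stably $\kappa^*TM$. The bundle $E_\rho$ is pulled back from the wedge
of $M$ and $k$ circles, and it is orientable over the circles. So $E_\rho\cong\kappa^*E_{\rho'}$,
where $\rho'=\rho|_{\pi_1(M)}$. The space $N_0$ is homotopy equivalent to a wedge of circles and
3-spheres, and its projection to each of these extends over $X$. Hence
$\KO{}^{-1}(X)\to\KO{}^{-1}(N_0)$ is onto, and $\kappa^*:\KO(M)\to\KO(X)$ is injective. It follows
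that $TM$ is stably isomorphic to $E_{\rho'}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{four}]
Since $M$ is spin, $TM$ is trivial off a disc. So it is stably $\kappa^*\alpha$, where
$\kappa:M\to S^4$ collapses the complement of the disc and $\alpha\in\pi_4(BO)=\Z$. The generator
has Pontryagin number $\pm2$, so the signature theorem gives $\alpha=\pm\frac32\sigma(M)$. If
$\sigma(M)=0$, then $M$ is stably parallelizable and Theorem \ref{main} gives (1).

In general $8$ divides $\sigma(M)$, so $\alpha$ is even. The tangent bundle of
$M'=M\#(S^1\tilde\times S^3)$ is stably $\det TM'\oplus\kappa^*\alpha$, where $\kappa$ is now the
collapse map of $M'$. As $M'$ is nonorientable, $\kappa$ is homotopic to its composition with a
reflection of $S^4$. Hence $2\kappa^*=0$ on $\pi_4(BO)$, and $\kappa^*\alpha=0$. The line bundle
$\det TM'$ is flat and orthogonal, so $M'$ is formally flat and (2) follows.
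\end{proof}

The same argument has a relative version, with no restriction on the holonomy.

\begin{thm}\label{embed}
Let $W$ be a compact connected submanifold of codimension zero, with nonempty boundary, in a
conformally flat $n$-manifold, and let $DW$ be its double. Then for all large $k$ the conformal
structure of $W$ extends to a flat conformal structure on $DW\#Z_n\#k(S^1\times S^{n-1})$.
\end{thm}

\begin{proof}
Let $W'$ be the union of $W$ and a closed exterior collar. The formal structure of $W'$ extends over
$W'\times[0,1]$, whose boundary is diffeomorphic to $DW$. So $DW$ has a formal structure that comes
from the given Moebius structure near $W$. Apply Proposition \ref{soft} to the connected manifold
$DW\setminus\inte W$, and fill the holes as before.
\end{proof}

\begin{proof}[Proof of Theorem \ref{summand}]
The manifold $M\setminus\{p\}$ is diffeomorphic to an open subset of $M\#N$, so (1) implies (2).
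Conditions (2) and (3) are equivalent by Theorem \ref{GP}. Given (2), apply Theorem \ref{embed} to
the complement $W$ of an open disc about $p$. Its double is the connected sum of $M$ with its mirror
image $\overline M$. So (1) holds with $N=\overline M\#Z_n\#k(S^1\times S^{n-1})$, which is
orientable if $M$ is.
\end{proof}

Kapovich deduced from his theorem that every finitely presented group is a free factor of the
fundamental group of a complex 3-fold with a complex-projective structure. The complementary factor
can now be taken to be a free group.

\begin{cor}
Let $\Ga$ be a finitely presented group. For all large $k$, the free product of $\Ga$ with the free
group of rank $k$ is the fundamental group of a closed orientable conformally flat 4-manifold, and
also of a compact complex 3-fold with a flat complex-projective structure.
\end{cor}

\begin{proof}
Embed a finite 2-complex with fundamental group $\Ga$ in $\R^5$. The boundary $M$ of a smooth regular
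neighborhood is stably parallelizable and has $\pi_1(M)=\Ga$. By Theorem \ref{four},
$M\#k(S^1\times S^3)$ is conformally flat for large $k$. As in \cite{Kap}, pass to its twistor space
\cite{AHS}. This is an $S^2$-bundle over it, locally modeled on $\mathbb{CP}^3$ with projective
transition maps.
\end{proof}

\end{document}
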